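# The Huang–Yang formula for hard spheres and hard discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1957 Huang and Yang predicted the first three terms in the ground state energy of a dilute gas of fermionic hard spheres. We prove their formula, with matching upper and lower bounds. The proof covers every repulsive radial interaction of finite range, any number of spin states and any polarization. It also proves the corresponding three-term expansion in two dimensions. As a consequence we obtain Belyakov's formula for the momentum distribution of the true ground state, away from the Fermi surface.

## 1. Results

Let $d\in\{2,3\}$. Consider fermions with $q\ge2$ spin states on the $d$-dimensional torus of side $L$, with Hamiltonian
$$H=T+V=-\sum_i\Delta_i+\sum_{i<j}v(x_i-x_j).$$
The potential $v:\mathbb R^d\to[0,\infty]$ is measurable and radial, vanishes for $|x|>R$, and has scattering length $\mathfrak a>0$. Hard spheres and hard discs correspond to $v=\infty$ on $|x|\le R=\mathfrak a$. Let $e$ be the ground state energy per volume in the thermodynamic limit, at spin densities $\rho_1,\dots,\rho_q$. At low density this limit exists and is independent of boundary conditions [Ro].

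Write $\int_k=(2\pi)^{-d}\int dk$. Let $B_\sigma=\{|k|\le\kappa_\sigma\}$ be the Fermi ball, so that $\int_{k\in B_\sigma}1=\rho_\sigma$. Set
$$k_F=\max_\sigma\kappa_\sigma,\qquad \varepsilon_{k\sigma}=|k^2-\kappa_\sigma^2|,\qquad e_0=\sum_\sigma\int_{k\in B_\sigma}k^2,\qquad \Pi=\sum_{\sigma<\tau}\rho_\sigma\rho_\tau .$$
With $\gamma$ denoting Euler's constant, define
$$g=8\pi\mathfrak a,\quad \eta=0\quad(d=3);\qquad g=\frac{4\pi}{\ln\big(2e^{-\gamma}/(k_F\mathfrak a)\big)},\quad\eta(p)=\mathbf 1_{|p|<k_F}\quad(d=2).$$

An *excitation* scatters $r\in B_\sigma$ and $r'\in B_\tau$ to momenta $k,k'$ with $k+k'=r+r'$. We write
$$p=\tfrac12(k-k'),\qquad \omega=k^2+k'^2-r^2-r'^2,\qquad Q=\mathbf 1_{k\notin B_\sigma}\mathbf 1_{k'\notin B_\tau},$$
and define
$$\int_{\rm ex}(\cdot)=\sum_{\sigma<\tau}\int_{r\in B_\sigma}\int_{r'\in B_\tau}\int_pQ\,(\cdot),\qquad I=\sum_{\sigma<\tau}\int_{r\in B_\sigma}\int_{r'\in B_\tau}\int_p\Big[\frac{1-\eta(p)}{2p^2}-\frac Q\omega\Big].$$
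The small parameter is $\lambda=gk_F^{d-2}$.

**Theorem 1.** There is an absolute constant $\theta>0$, and there are $c,C>0$ depending only on $q$ and $R/\mathfrak a$, such that for $k_F\mathfrak a\le c$,
$$\big|e-e_0-g\Pi-g^2I\big|\le Ck_F^{d+2}\lambda^{2+\theta}.$$

For $d=3$ and $\rho_\sigma=\rho/q$, the known value of $I$ (see [GHNS1]) gives the formula of Huang and Yang [HY]:
$$\frac e{\rho k_F^2}=\frac35+(q-1)\frac{2}{3\pi}k_F\mathfrak a+(q-1)\frac{4(11-2\ln2)}{35\pi^2}(k_F\mathfrak a)^2+O\big((k_F\mathfrak a)^{2+\theta}\big).$$

In finite volume we always take $N_\sigma=\#(B_\sigma\cap\frac{2\pi}L\mathbb Z^d)$ particles of spin $\sigma$. For a given state, let $n_{k\sigma}=\langle a_{k\sigma}^*a_{k\sigma}\rangle$ if $k\notin B_\sigma$, and $n_{k\sigma}=1-\langle a_{k\sigma}^*a_{k\sigma}\rangle$ if $k\in B_\sigma$. For functions $\psi_\sigma(k)$ put
$$\psi^{(4)}=\psi_\sigma(k)+\psi_\tau(k')+\psi_\sigma(r)+\psi_\tau(r').$$

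**Theorem 2.** Under the same assumptions, let $\psi_\sigma$ be real and continuous with $|\psi_\sigma(k)|\le\min(1,\varepsilon_{k\sigma}/k_F^2)$. Then any family of ground states satisfies
$$\limsup_{L\to\infty}\Big|L^{-d}\sum_{k,\sigma}\psi_\sigma(k)n_{k\sigma}-g^2\int_{\rm ex}\frac{\psi^{(4)}}{\omega^2}\Big|\le Ck_F^d\lambda^{2+\theta}.$$

### Previous results and what is new

**Three dimensions.** Giacomelli, Hainzl, Nam and Seiringer proved the Huang–Yang formula for spin $\frac12$ and $v\in L^2$ [GHNS1, GHNS2]. See also [CWZ] for low temperatures. These results exclude hard spheres. For hard spheres, the best lower bound had error $\mathfrak a\rho^2(\rho\mathfrak a^3)^{1/39}$ (Lieb, Seiringer and Solovej [LSS]). The best upper bound had error $\mathfrak a\rho^2(\rho\mathfrak a^3)^{1/3-\epsilon}$ (Lauritsen [La]). Both errors exceed the Huang–Yang term, so both bounds in Theorem 1 are new for hard spheres.

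**Two dimensions.** The first two terms are due to [LSS]. Hainzl, Saxler and Seiringer [HSS] proved the three-term upper bound and conjectured the matching lower bound. Our lower bound is new even for smooth $v$.

**Momentum distribution.** Benedikter, Giacomelli, Lauritsen and Lill [BGLL] verified Belyakov's formula [Be] for a trial state, with $d=3$ and $v\in L^2$. They left the true ground state open. Theorem 2 treats the ground state, but makes no claim about a jump at the Fermi surface.

We do not optimize $\theta$. The papers [GHNS1, GHNS2] have explicit exponents. The upper bound of [HSS] has a smaller remainder than ours and allows decaying tails.

### Method

The upper bound builds on the key idea of [La], which develops [GGR, LS]. In a fermionic Jastrow state, the normalization can be cancelled exactly against the numerator, and the linked terms that remain are controlled by Gram bounds. Lemma 4 is a recursive form of this cancellation, in the spirit of the Kirkwood–Salsburg equations. It is uniform in the volume, and it applies to every vector with bounded momenta, not only to Slater determinants.

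We can therefore put the Jastrow factor on top of a coupled-cluster state [CK] that contains the Pauli-blocked correlations. Products of a Jastrow factor and a correlated state are also used in [BBCOS, HSS].

For the lower bound we complete squares, as in [FS, GHNS2], and we use the Laplace representation of energy denominators from [GHNS1]. As in [LSS], only the kinetic energy of high momenta is spent on removing the hard core. The new step is Lemma 8, which does this with second-order accuracy and with no dependence on the size of $v$.

## 2. Preliminaries

By scaling we take $k_F=1$, so $\lambda=g$. In both dimensions
$$R\le Cg,\qquad R^{d-1}\le Cg^2.\tag{2.1}$$
Let $K=g^{-\alpha}$, where $\alpha>0$ is a small absolute constant fixed at the end. The symbol $K^C$ denotes a power of $K$ whose exponent is absolute and independent of $\alpha$. Taking $\alpha$ and then $g$ small, we may absorb constants into $K^C$ and assume that every quantity $K^Cg^{1/2}$ below is small.

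The limit $L\to\infty$ is taken first, and all estimates are for $L$ large. We also write $\int_k$ and $\int_{\rm ex}$ for the corresponding Riemann sums. Errors that vanish as $L\to\infty$ are absorbed into the other errors.

### 2.1 Integrals

For $s\le1$, the set $\{k:\varepsilon_{k\sigma}\le s\}$ has measure at most $Cs$. Where $Q=1$, we have $\omega=\varepsilon_{k\sigma}+\varepsilon_{k'\tau}+\varepsilon_{r\sigma}+\varepsilon_{r'\tau}$. Also $\omega=2p^2-\frac12(r-r')^2$. Hence $I$ converges absolutely, and
$$\int_{\rm ex}\mathbf 1_{\omega\le s}\le Cs^3\quad(s\le1),\qquad\int_{\rm ex}\omega^{-2}\le C,\qquad|I|\le C.\tag{2.2}$$
In terms of the momentum transfer $\xi=k-r$,
$$I=\lim_{\Lambda\to\infty}\sum_{\sigma<\tau}\int_{|\xi|<\Lambda}\int_{r\in B_\sigma}\int_{r'\in B_\tau}\Big[\frac{1-\eta(\xi)}{2\xi^2}-\frac Q\omega\Big].\tag{2.3}$$
Indeed, for fixed $r,r'$, the balls $|p|<\Lambda$ and $|\xi|<\Lambda$ have equal volume. Their symmetric difference has volume $O(\Lambda^{d-1})$, and on it $1/\omega=1/(2\Lambda^2)+O(\Lambda^{-3})$.

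### 2.2 Scattering

Let $G(x)=1/(8\pi|x|)$ for $d=3$, and $G(x)=\frac1{4\pi}\ln(2e^{-\gamma}/|x|)$ for $d=2$. Then $-2\Delta G=\delta$ and $G(x)=\int_p(e^{ip\cdot x}-\eta(p))/(2p^2)$. For a compactly supported radial probability measure $\mu$ of finite energy, this gives
$$\langle\mu,G*\mu\rangle=\int_p\frac{\hat\mu(p)^2-\eta(p)}{2p^2}.\tag{2.4}$$

We use the following standard facts [LSSY, Appendix C]. The zero-energy scattering solution $f_0$ is nonnegative, radial and nondecreasing. Normalize it by $f_0=1-gG$ for $|x|\ge R$. For $\ell>R$, the function $f_0/f_0(\ell)$ minimizes $\int_{|x|<\ell}(2|\nabla f|^2+vf^2)$ with boundary value $1$. The minimum is $g/(1-gG(\ell))$. For bounded $v$ we have $2\Delta f_0=vf_0$.

### 2.3 Operators

For square-summable $m$, write
$$a_\sigma[m]=L^{-d/2}\sum_km(k)a_{k\sigma}=\int\check m(y)a_\sigma(y)\,dy .$$
The anticommutation relations give $\|a_\sigma[m]\|^2=\int_k|m|^2=\|\check m\|_2^2$. This is our substitute for the Gram bound. We write $O(x)$ for the translate of an operator $O$, so that $a_\sigma[m](x)=a_\sigma[me^{ik\cdot x}]$.

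Let $\Omega$ be the filled Fermi sea and $E_0$ its kinetic energy. Put $c_{k\sigma}=a_{k\sigma}$ for $k\notin B_\sigma$, and $c_{k\sigma}=a^*_{k\sigma}$ for $k\in B_\sigma$. These operators annihilate $\Omega$. Set $c_\sigma[m]=L^{-d/2}\sum_km(k)c_{k\sigma}$.

Call $\Psi$ *admissible* if it is normalized, has particle numbers $N_\sigma$, and has definite total momentum. Such a state has, for each spin, as many holes as excited particles. Moreover,
$$\|c_\sigma[m]\Psi\|^2=\int_k|m|^2n_{k\sigma},\qquad\langle T\rangle_\Psi-E_0=L^d\sum_\sigma\int_k\varepsilon_{k\sigma}n_{k\sigma}.\tag{2.5}$$
Similarly $\|a_\sigma[m]\Psi\|\le C\|m\|_\infty$. We write $\mathcal E(\Psi)=L^{-d}(\langle H\rangle_\Psi-E_0)$.

We use three definitions.

- An operator is *tame* if it is an integral, against a complex measure of total variation at most $K^C$, of monomials of bounded degree in factors $a_\sigma[m]$ and $a_\sigma[m]^*$ with $|m|\le\mathbf 1_{|k|\le4K}$.
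- It is *local* if, in addition, every factor has $\|\check m\|_1\le1$.
- A kernel $w(k_1,\dots,k_n)$ with $n\le4$ is *regular* if it is supported in $|k_i|\le3K$ and its derivatives of orders $0,\dots,20$ are bounded by $K^C$.

Tame operators have norm at most $K^C$. Both classes of operators are stable under products, adjoints and translations.

Fix a smooth cutoff $\vartheta$, equal to $1$ on $|k|\le3K$ and supported in $|k|\le4K$, with $\|\check\vartheta\|_1\le C$. By Fourier inversion, a regular kernel is a superposition of the products $\prod_i\vartheta(k_i)e^{ik_i\cdot x_i}$ with total weight at most $K^C$. Hence $L^{-nd/2}\sum w\,a^\#_{k_1}\cdots a^\#_{k_n}$ is local when $w$ is regular.

*Wick ordering* always means moving the $c^*$ to the left of the $c$. Wick ordering and (2.5) give, for tame $O$ and admissible $\Psi$,
$$|\langle O\rangle_\Psi-\langle O\rangle_\Omega|\le K^C\Big(\sum_\sigma\int_kn_{k\sigma}\Big)^{1/2}.\tag{2.6}$$

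Finally, for a real function $w$ of the excitation, define
$$\mathcal M[w]=L^{-d}\sum_{\sigma<\tau}\ \sum_{\substack{r\in B_\sigma,\ r'\in B_\tau\\k+k'=r+r'}}Q\,w\;a^*_{r\sigma}a^*_{r'\tau}a_{k'\tau}a_{k\sigma}.$$
This is a quartic form in the annihilators $c$, and $\langle\mathcal M[w]^*\Omega,\mathcal M[w']^*\Omega\rangle=L^d\int_{\rm ex}ww'$.

## 3. The upper bound

**Proposition 3.** There is an admissible $\Psi$ with
$$\mathcal E(\Psi)\le g\Pi+g^2I+Cg^2K^{-1/6}+K^Cg^{5/2}.$$

### 3.1 The Jastrow factor

Let $\ell=K^{-1/3}$. Set $f=f_0/f_0(\ell)$ for $|x|\le\ell$, and $f=1$ otherwise. Put $\varphi=1-f$ and $v_f=2|\nabla f|^2+vf^2$. Then $0\le f\le1$,
$$\int v_f=g_\ell:=\frac g{1-gG(\ell)},\qquad\text{and}\qquad\varphi=g_\ell\,(G-G(\ell))_+\quad\text{for }|x|\ge R.$$
Let $U$ be the uniform probability measure on $|x|=\ell$. The Fourier transform of $(G-G(\ell))_+=G-G*U$ is
$$u(\xi)=\frac{1-\hat U(\xi)}{2\xi^2}.$$
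This function and its derivatives are bounded by $C\ell^2$.

Use the explicit formula on $|x|\ge R$, and use (2.1) and the monotonicity of $f$ on $|x|\le R$. This gives
$$\|\varphi\|_1+\|\varphi\|_2\le Cg\ell^{1/2},\quad\|\nabla f\|_1\le Cg\ell,\quad\int|x|^2v_f\le Cg^2\ell,\quad\hat\varphi=gu+O(K^Cg^2).\tag{3.1}$$

On Fock space define the multiplication operators
$$F=\prod_{i<j}f(x_i-x_j),\qquad F_y=\prod_if(y-x_i),\qquad J_y=\sum_i\varphi(y-x_i).$$
They satisfy
$$a_\sigma(y)F=F_yFa_\sigma(y),\qquad0\le1-F_y\le J_y,\qquad0\le2J_y-(1-F_y^2)\le2J_y^2.\tag{3.2}$$
The last inequalities follow from $1-2J_y\le F_y^2\le e^{-2J_y}$.

Write $\langle\Phi,\Phi'\rangle_F=\langle F\Phi,F\Phi'\rangle$. Let $\mathcal F$ be the finite-dimensional Fock space over the modes $|k|\le4K$. For $\Phi,\Phi'\in\mathcal F$, (3.2) gives
$$Fa_\sigma[m]\Phi=a_\sigma[m]F\Phi+\int\check m(y)(1-F_y)Fa_\sigma(y)\Phi\,dy,\tag{3.3}$$
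$$\langle\Phi',a_\sigma[m]^*\Phi\rangle_F=\int\overline{\check m(y)}\,\langle F_y^2a_\sigma(y)\Phi',\Phi\rangle_F\,dy.\tag{3.4}$$
Expanding $J_y^2$ into its one-body and two-body parts, and using $F_z\le1$, gives
$$\|J_y\Phi\|_F\le C\|\varphi\|_2\sup\|a(z)\Phi\|_F+C\|\varphi\|_1\sup\|a(z)a(z')\Phi\|_F.\tag{3.5}$$
Here and below, omitted spin indices are arbitrary, and suprema include them.

**Lemma 4 (cancellation of the normalization).** For every $\Phi\in\mathcal F$ and every local $O$:

1. $\|a(x)\Phi\|_F\le K^C\|\Phi\|_F$ and $\|J_y\Phi\|_F\le K^Cg\|\Phi\|_F$.
2. $\|O\Phi\|_F\le K^C\|\Phi\|_F$ and $\|(FO-OF)\Phi\|\le K^Cg^{1/2}\|\Phi\|_F$.

*Proof.* (1) Choose a smooth cutoff $m_0$ equal to $1$ on $|k|\le4K$, with $\|\check m_0\|_1\le C$ and $\beta:=2\|\check m_0\|_2\le K^C$. We show by induction on the particle number $n$ that
$$M:=\sup\|a(x)\Phi\|_F\le\beta\|\Phi\|_F.$$
The case $n=0$ is trivial. Suppose the claim holds for fewer than $n$ particles. Then (3.5), applied to $a(y)\Phi\in\mathcal F$, gives $\|J_ya(y)\Phi\|_F\le Cg(\beta+\beta^2)M$. Since $a(x)\Phi=a[m_0](x)\Phi$, identity (3.3) yields
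$$M\le\tfrac\beta2\|\Phi\|_F+Cg(\beta+\beta^2)M.$$
The last coefficient is at most $\frac12$, which closes the induction. Different particle numbers are orthogonal for $\langle\cdot,\cdot\rangle_F$, so the bound holds on all of $\mathcal F$. The bound on $J_y$ follows from (3.5).

(2) Local factors preserve $\mathcal F$. By telescoping, it therefore suffices to treat one factor $a=a_\sigma[m]$ or $a^*$. For $a$, both claims follow from (1) and (3.3), even with $g$ in place of $g^{1/2}$.

For $a^*$, take $\Phi'=a^*\Phi$ in (3.4). Together with (1), this gives $\|a^*\Phi\|_F\le K^C\|\Phi\|_F$. Also by (3.4) and (1),
$$|\langle\Phi',a^*\Phi\rangle_F-\langle a\Phi',\Phi\rangle_F|\le K^Cg\|\Phi'\|_F\|\Phi\|_F.$$
Let $\|\Phi\|_F=1$ and $X=\langle\Phi,aa^*\Phi\rangle_F$, and write $\approx$ for equality up to $O(K^Cg)$. Then
$$\|Fa^*\Phi\|^2\approx X,\qquad\langle a^*F\Phi,Fa^*\Phi\rangle=\langle F\Phi,aFa^*\Phi\rangle\approx X,$$
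$$\|a^*F\Phi\|^2=\|\check m\|_2^2-\|aF\Phi\|^2\approx\|\check m\|_2^2-\langle\Phi,a^*a\Phi\rangle_F=X.$$
Hence $\|(Fa^*-a^*F)\Phi\|^2\le K^Cg$. ∎

### 3.2 The trial state

Let $\zeta(k,k',r,r')\in[0,1]$ be a regular product of four cutoffs with the following properties.

- It vanishes unless $r,r'$ lie inside and $k,k'$ lie outside their Fermi balls, all four energies $\varepsilon$ are at least $1/K$, and $|k|,|k'|\le2K$.
- It equals $1$ if, in addition, all four energies are at least $2/K$ and $|k|,|k'|\le K$.

Define
$$t=\zeta\Big(\frac1\omega-u(k-r)\Big),\qquad S=\mathcal M[t]^*,\qquad\Phi=\frac{e^{-gS}\Omega}{\|e^{-gS}\Omega\|_F},\qquad\Psi=F\Phi.$$
The kernels $t$ and $\omega t$ are regular. The denominator is nonzero, since iterating Lemma 4(1) down to zero particles shows that $F$ is injective on $\mathcal F$. The state $\Psi$ is admissible.

The operator $S$ is an even polynomial in the $c^*$. Therefore
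$$T\Phi=E_0\Phi-g\mathcal M[\omega t]^*\Phi,\qquad c\,\Phi=-g[c,S]\Phi.\tag{3.6}$$
We use the second identity for $c=a_\sigma[m\mathbf 1_{B_\sigma^c}](x)$, with $m$ regular or $m=1$. In these cases $[c,S]$ is the translate of a sum of cubic operators with regular kernels, so it is local.

On vectors containing only momenta $|k|\le3K$, we may replace $a(x)$ by the local operator $a[\vartheta](x)$. We do so without comment.

**Lemma 5.** We have $\sum_\sigma\int_kn_{k\sigma}\le K^Cg^2$. For local $O,O'$,
$$\langle O'\Phi,O\Phi\rangle_F=\langle O'\Omega,O\Omega\rangle+O(K^Cg^{1/2}).\tag{3.7}$$
Moreover,
$$\|a(x_1)\cdots a(x_n)\Phi\|_F\le C\quad(n\le4),\qquad\|a_\sigma(y)a_\sigma(x)\Phi\|_F\le C|x-y|,\tag{3.8}$$
$$\|J_ya(x_1)\cdots a(x_n)\Phi\|_F\le Cg\ell^{1/2}\quad(n\le2),\qquad\|(a[m]F-Fa[m])\Phi\|\le Cg\ell^{1/2}\|m\|_\infty.\tag{3.9}$$

*Proof.* The vectors $(a_kF-Fa_k)\Phi$ have distinct momenta, so they are orthogonal. Plancherel's theorem and (3.2) give
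$$\|(a[m]F-Fa[m])\Phi\|\le\|m\|_\infty\sup_y\|J_ya(y)\Phi\|_F.\tag{3.10}$$
By Lemma 4, the right side is at most $K^Cg\|m\|_\infty$. Let $m$ increase to $\mathbf 1_{B_\sigma^c}$. Then $\|Fa_\sigma[m]\Phi\|\le K^Cg$ by (3.6) and Lemma 4, so $\int_{k\notin B_\sigma}n_{k\sigma}\le K^Cg^2$. There are equally many holes, which proves the first claim.

Lemma 4(2) and (2.6) now give (3.7). Applying (3.7) to products of fields gives the first bound in (3.8). Applying it to $a_\sigma(y)\nabla a_\sigma(x)$, and using $a_\sigma(y)^2=0$, gives the second. Finally, (3.9) follows from (3.1), (3.5), (3.8) and (3.10). ∎

We next compute the two first-order linked terms that enter the energy.

**Lemma 6.** Uniformly in $x,y$,
$$\sum_{\sigma<\tau}\|a_\tau(y)a_\sigma(x)\Phi\|_F^2=\Pi-2g\int_{\rm ex}t\cos\big((k-r)\cdot(x-y)\big)+O(g\ell^{1/2}+K^Cg^{3/2}).\tag{3.11}$$
Furthermore, with $u=u(k-r)$,
$$L^{-d}\langle\Phi,\mathcal M[\omega t]^*\Phi\rangle_F=-g\int_{\rm ex}\omega t\,(t+2u)+O(K^Cg^{3/2}).\tag{3.12}$$

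*Proof of (3.11).* Fix a smooth cutoff $0\le m_1\le1$, equal to $1$ on $|k|\le1$ and supported in $|k|\le2$. Let $b_\sigma=a_\sigma[m_1]$ and $b'_\sigma=a_\sigma[\vartheta-m_1]$. Split $\mathcal P=a_\tau(y)a_\sigma(x)$ as $\mathcal P_0+\mathcal P_1$, where
$$\mathcal P_0=b_\tau(y)b_\sigma(x),\qquad\mathcal P_1=a_\tau(y)b'_\sigma(x)-b_\sigma(x)b'_\tau(y).$$
By (3.6), $\mathcal P_1\Phi=-gO_1\Phi$ for a local $O_1$ with $O_1\Omega=\mathcal P_1S\Omega$. Thus (3.7) gives
$$\|\mathcal P\Phi\|_F^2=\|\mathcal P_0\Phi\|_F^2-2g\operatorname{Re}\langle\mathcal P_0\Omega,\mathcal P_1S\Omega\rangle+O(K^Cg^{3/2}).$$
Both $\|b_\sigma\|$ and $\|\check m_1\|_1$ are bounded by $C$. Applying (3.3) twice and using (3.9), we get
$$\|\mathcal P_0\Phi\|_F^2=\|\mathcal P_0\Psi\|^2+O(g\ell^{1/2}).$$

Now Wick order $\mathcal P_0^*\mathcal P_0$ and take the expectation in $\Psi$.

- The constant is $\rho_\sigma\rho_\tau$.
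- Terms containing both a $c$ and a $c^*$ contribute $O(K^Cg^2)$, by Lemma 5.
- Quadratic terms $cc$ and $c^*c^*$ change the total momentum, so they contribute zero.

There remain a product $c_1c_2c_3c_4$ of annihilators of norm at most $C$, and its adjoint. We may order it so that $c_4=a_\sigma[m_1\mathbf 1_{B_\sigma^c}](x)$. By (3.9), (3.6) and Lemma 4(2), we have in norm
$$c_4\Psi=-g[c_4,S]\Psi+O(g\ell^{1/2}+K^Cg^{3/2}).$$
By (2.6), up to the same error,
$$\langle c_1c_2c_3c_4\rangle_\Psi=-g\langle\Omega,c_1c_2c_3c_4S\Omega\rangle=-g\langle\mathcal P_0\Omega,\mathcal P_0S\Omega\rangle.$$
Since $\mathcal P_0\Omega=\mathcal P\Omega$, the first-order terms add up to $-2g\operatorname{Re}\langle\mathcal P\Omega,\mathcal PS\Omega\rangle$. Finally,
$$\sum_{\sigma<\tau}\langle\mathcal P\Omega,\mathcal PS\Omega\rangle=\int_{\rm ex}t\,e^{i(k-r)\cdot(x-y)}.$$

*Proof of (3.12).* Pull out the factor $a^*_{k\sigma}$ and write
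$$\mathcal M[\omega t]^*=\sum_\sigma\int a_\sigma(y)^*O_\sigma(y)\,dy.$$
Here $O_\sigma$ is a sum of cubic operators with regular kernels. As a function of $y$, $O_\sigma(y)$ has only Fourier modes $k\notin B_\sigma$. With $c_\sigma(y)=a_\sigma[\mathbf 1_{B_\sigma^c}](y)$, identity (3.2) therefore gives
$$\langle\Phi,\mathcal M[\omega t]^*\Phi\rangle_F=\sum_\sigma\int\Big[\langle c_\sigma(y)\Phi,O_\sigma(y)\Phi\rangle_F-\langle(1-F_y^2)a_\sigma(y)\Phi,O_\sigma(y)\Phi\rangle_F\Big]dy.$$
By (3.6) and (3.7), the first inner product is $-g\langle c_\sigma(y)S\Omega,O_\sigma(y)\Omega\rangle+O(K^Cg^{3/2})$.

In the second, put $\Phi_1=a_\sigma(y)\Phi$ and $\Phi_2=O_\sigma(y)\Phi$. By (3.2), replacing $1-F_y^2$ by $2J_y$ costs at most $2\|J_y\Phi_1\|_F\|J_y\Phi_2\|_F\le K^Cg^2$. Next,
$$\langle J_y\Phi_1,\Phi_2\rangle_F=\sum_\nu\int\varphi(y-z)\langle F_z^2a_\nu(z)\Phi_1,a_\nu(z)\Phi_2\rangle_F\,dz.$$
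Replace $F_z^2$ by $1$ using Lemma 4, and apply (3.7). The result is $\langle J_ya_\sigma(y)\Omega,O_\sigma(y)\Omega\rangle+O(K^Cg^{3/2})$.

Let $J=\sum_{i<j}\varphi(x_i-x_j)$, so that $J_ya_\sigma(y)=a_\sigma(y)J-Ja_\sigma(y)$. The term $Ja_\sigma(y)\Omega$ has only Fourier modes in $B_\sigma$, and so drops out of the $y$-integral. Altogether,
$$\langle\Phi,\mathcal M[\omega t]^*\Phi\rangle_F=-\langle(gS+2J)\Omega,\mathcal M[\omega t]^*\Omega\rangle+O(L^dK^Cg^{3/2}).$$
The inner product on the right equals $L^d\int_{\rm ex}\omega t\,(gt+2\hat\varphi(k-r))$. Now use (3.1). ∎

### 3.3 Proof of Proposition 3

Integration by parts gives
$$\langle H\rangle_\Psi=\operatorname{Re}\langle\Phi,T\Phi\rangle_F+\int(|\nabla F|^2+VF^2)|\Phi|^2.$$
Since $0\le f\le1$, the last integral is at most
$$\frac12\sum_{\sigma,\tau}\iint v_f(x-y)\|a_\tau(y)a_\sigma(x)\Phi\|_F^2+\sum_{\rm spins}\iiint|\nabla f(x-y)||\nabla f(x-z)|\,\|a(z)a(y)a(x)\Phi\|_F^2.$$
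By (3.1) and (3.8), the equal-spin terms and the three-body term are $O(L^dg^2\ell)$.

For the other terms we use (3.6) and Lemma 6. Note that $g_\ell=g+g^2G(\ell)+O(K^Cg^3)$, and that $\hat v_f(k-r)=g+O(K^Cg^2)$ on the support of $t$. We obtain
$$\mathcal E(\Psi)\le g\Pi+g^2I'+Cg^2\ell^{1/2}+K^Cg^{5/2},$$
where
$$I'=G(\ell)\Pi+\int_{\rm ex}(\omega t^2+2\omega tu-2t)=G(\ell)\Pi-\int_{\rm ex}(2\zeta-\zeta^2)\frac{(1-\omega u)^2}\omega.$$
It remains to show that $I'=I+O(\ell)$.

First we remove $\zeta$. With $\xi=k-r$, we have $\omega=2\xi^2+2\xi\cdot(r-r')$ and $1-\omega u=\hat U-2u\,\xi\cdot(r-r')$. For $|\xi|\ge3$, the bound $\hat U^2\le C(1+\ell|\xi|)^{1-d}$ gives
$$\frac{(1-\omega u)^2}\omega\le C|\xi|^{-2}(1+\ell|\xi|)^{1-d}+C|\xi|^{-4}.$$
The set where $\zeta\ne1$ is covered by three regions.

- The region $|\xi|\ge K-1$ contributes at most $C/(\ell^2K)=C\ell$.
- The region where $|\xi|\ge3$ and a hole has energy below $2/K$ contributes at most $C/(K\ell)$.
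- The part with $|\xi|\le3$ has measure at most $C/K$, and the integrand there is at most $C/\omega$. By (2.2) and Cauchy–Schwarz it contributes at most $CK^{-1/2}$.

So we may set $\zeta=1$ at cost $C\ell$.

By (2.4) and Newton's theorem, $G(\ell)=\int_\xi(\hat U^2-\eta)/(2\xi^2)$. Since $\hat U=1-2\xi^2u$,
$$\frac{\hat U^2-\eta}{2\xi^2}-Q\frac{(1-\omega u)^2}\omega=\Big[\frac{1-\eta}{2\xi^2}-\frac Q\omega\Big]-2u(1-Q)+u^2(2\xi^2-Q\omega).$$
The bracket integrates to $I$ by (2.3). For $|\xi|>2$ we have $Q=1$, and the other two terms integrate to zero over $r,r'$. For $|\xi|\le2$ they are $O(\ell^2)$. ∎

## 4. The lower bound

Throughout this section $v$ is bounded, but no constant depends on $\|v\|_\infty$. The state $\Psi$ is admissible and satisfies
$$\mathcal E(\Psi)\le g\Pi+Cg^2.\tag{4.1}$$
By density we may assume in the calculations that $\Psi$ is a finite combination of plane-wave determinants. We write $\langle\cdot\rangle$ for expectations in $\Psi$.

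Let $\chi(k)=\chi_1(|k|/K)^2$, where $0\le\chi_1\le1$ is smooth, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. Set
$$E_k=k^2-2,\qquad\tilde\varepsilon_{k\sigma}=\varepsilon_{k\sigma}-\chi(k)E_k,\qquad D=\sum_\sigma\int_k\tilde\varepsilon_{k\sigma}n_{k\sigma}.$$
Then $\min(\varepsilon,1)\le\tilde\varepsilon\le4K^2$. We spend the kinetic energy $\chi(k)E_k$ on the short-range correlations and keep $D$.

For $P=k+k'$ with $|P|\le6$, define
$$h(k,k')=\frac{\chi(k)E_k+\chi(k')E_{k'}}{E_k+E_{k'}}\in[0,1],$$
with $h=0$ when $|k|,|k'|\le K$. We have
$$h=\frac{\chi(k)+\chi(k')}2+\frac{(\chi(k)-\chi(k'))(E_k-E_{k'})}{2(E_k+E_{k'})}.$$
Taylor expansion around $p=(k-k')/2$ therefore gives
$$h=\chi(p)+O(K^{-2})\mathbf 1_{K/2\le|p|\le3K},\qquad E_k+E_{k'}=2p^2+O(1).\tag{4.2}$$

Fix a smooth $\chi_0(P)$, equal to $1$ on $|P|\le4$ and supported in $|P|<6$. Then $w=(1-h)\chi_0(P)$ is a regular kernel.

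For an excitation, let $\tilde\omega$ be the sum of its four energies $\tilde\varepsilon$. Since $E_k+E_{k'}\le\omega$, we have $\tilde\omega=\omega-h(E_k+E_{k'})\ge w\omega$. With a power $s_0=K^C\ge K$ chosen in §4.3, set
$$\tilde t=w\int_0^{s_0}e^{-s\tilde\omega}ds,\qquad\text{so that}\qquad0\le\tilde t\le\frac1\omega,\qquad\tilde\omega\tilde t^{\,2}\le\frac w\omega.\tag{4.3}$$
Finally, define
$$\Theta_{k\sigma}=[\mathcal M[\tilde t],c^*_{k\sigma}],\qquad\mathcal S=\sum_\sigma\int_k\tilde\varepsilon_{k\sigma}\|(c_{k\sigma}+g\Theta_{k\sigma}^*)\Psi\|^2\ge0.$$

**Proposition 7.** Under (4.1),
$$\mathcal E(\Psi)\ge g\Pi+g^2I+\mathcal S-Cg^2/K-K^Cg^{5/2}.$$

### 4.1 Removing the short distances

For $\sigma\ne\tau$, define the tame operators
$$A_{\sigma\tau}=a_\tau[\mathbf 1_{|k|\le2}]\,a_\sigma[\mathbf 1_{|k|\le2}],\qquad W_{\sigma\tau}=L^{-d}\sum_{k,k'}w(k,k')a_{k'\tau}a_{k\sigma}.$$
Note that $\|A_{\sigma\tau}\|\le C$. Let $\Gamma=\int_p(1-\chi-\eta)/(2p^2)$, which is $O(K)$. We omit the indices $\sigma\tau$ when they are clear.

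**Lemma 8.**
$$\mathcal E(\Psi)\ge D+\sum_{\sigma<\tau}\big\langle g(A^*W+W^*A-A^*A)+g^2\Gamma A^*A\big\rangle-Cg^2/K-K^Cg^3.$$

*Proof.* Let $\mu=vf_0/g$. By the scattering equation and Newton's theorem, $\mu$ is a radial probability density supported in $|x|\le R$, and $f_0=1-gG*\mu$. Hence
$$\int vf_0^2=g-g^2\langle\mu,G*\mu\rangle.$$
For a kernel $m$, put $X[m]=L^{-d}\sum_{k,k'}m(k,k')\hat\mu(p)a_{k'\tau}a_{k\sigma}$. Drop the equal-spin interaction, use translation invariance, and expand
$$\int v(z)\,\|a_\tau(-z/2)a_\sigma(z/2)\Psi-f_0(z)A\Psi\|^2dz\ge0.$$
This gives
$$L^{-d}\langle V\rangle\ge\sum_{\sigma<\tau}\Big[2g\operatorname{Re}\langle A^*X[1]\rangle-\big(g-g^2\langle\mu,G*\mu\rangle\big)\langle A^*A\rangle\Big].\tag{4.4}$$

Decompose $A=\sum_{|P|\le4}A_P$ according to the total momentum $P$ that is removed. The vectors $A_P\Psi$ are orthogonal, and only $|k+k'|\le4$ contributes to (4.4). So we may replace $X[1]$ there by $X[h]+X[w]$.

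Since $\mu$ is even, $(\hat\mu-1)w/R^2$ is a regular kernel. Replacing $X[w]$ by $W$ therefore costs at most $gR^2K^C\le K^Cg^3$.

To treat $X[h]$, put $k=P-k'$ and define
$$y(k',P)=\frac{\sqrt{\chi(k)E_k}\;\hat\mu(p)}{E_k+E_{k'}},$$
with $y=0$ where $\chi(k)=0$. Consider the vectors
$$Y_\sigma=L^{-d/2}\sum_{\tau\ne\sigma}\sum_{k',P}y(k',P)\,a^*_{k'\tau}A_{\sigma\tau,P}\Psi,\qquad Z_\sigma=a_\sigma\big[\sqrt{\chi E}\,\big]\Psi.$$
By (2.5),
$$L^{-d}(\langle T\rangle-E_0)=D+\sum_\sigma\|Z_\sigma\|^2.$$
Momentum conservation and $A_{\tau\sigma}=-A_{\sigma\tau}$ give $\sum_\sigma\langle Y_\sigma,Z_\sigma\rangle=\sum_{\sigma<\tau}\langle A^*X[h]\rangle$. From $\|Z_\sigma+gY_\sigma\|^2\ge0$ we conclude that
$$\sum_\sigma\|Z_\sigma\|^2+2g\operatorname{Re}\sum_{\sigma<\tau}\langle A^*X[h]\rangle\ge-g^2\sum_\sigma\|Y_\sigma\|^2.\tag{4.5}$$

We compute $\sum_\sigma\|Y_\sigma\|^2$ using $a_{k'\tau}a^*_{k''\tau'}=\delta_{k'k''}\delta_{\tau\tau'}-a^*_{k''\tau'}a_{k'\tau}$. By (4.2), the contraction contributes
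$$\sum_{\sigma<\tau}\sum_P\|A_P\Psi\|^2\int_{k'}\frac{h\,\hat\mu(p)^2}{E_k+E_{k'}}=\sum_{\sigma<\tau}\langle A^*A\rangle\int_p\frac{\chi\hat\mu^2}{2p^2}+O(1/K).\tag{4.6}$$
The Riemann sums converge uniformly in $P$, because $\mu\in L^2$ controls their tails.

For the remaining term, note that on $|P|\le6$ each $P$-derivative of $y$ is $O(1/K)$, uniformly in $k'$. A Fourier series on $[-2\pi,2\pi]^d$ thus gives
$$\chi_0(P)y(k',P)=\sum_{n\in\mathbb Z^d}y_n(k')e^{iP\cdot n/2},\qquad\sum_n\|y_n\|_\infty\le C/K.$$
The series also converges absolutely in $\ell^2$ with respect to $k'$. Consequently
$$Y_\sigma=\sum_{\tau\ne\sigma}\sum_na_\tau[\bar y_n]^*A_{\sigma\tau}(n/2)\Psi.$$
The remaining term in $\|Y_\sigma\|^2$ is therefore
$$-\sum_{\tau,\tau',n,n'}\big\langle a_{\tau'}[\bar y_{n'}]A_{\sigma\tau}(n/2)\Psi,\ a_\tau[\bar y_n]A_{\sigma\tau'}(n'/2)\Psi\big\rangle.$$
The operators $a[\bar y_n]$ commute with the bounded operators $A(x)$, and $\|a[\bar y_n]\Psi\|\le C\|y_n\|_\infty$. So this term is $O(K^{-2})$.

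Finally, (2.4) gives
$$\langle\mu,G*\mu\rangle-\int_p\frac{\chi\hat\mu^2}{2p^2}=\Gamma+O(R^2K^d).$$
Combining this with (4.4)–(4.6) proves the lemma. ∎

### 4.2 Products of annihilators

Set $\delta=\sqrt D+g$. Since $D\le\mathcal E(\Psi)\le Cg$, we have $\delta\le1$.

**Lemma 9.** Let $c_i(s)=c_{\sigma_i}[m_ie^{-s\tilde\varepsilon}]$ with $|m_i|\le\mathbf 1_{|k|\le4K}$, and let $\Psi_j(s)=c_1(s)\cdots c_j(s)\Psi$. Then
$$\|\Psi_1(0)\|\le K^C\delta^{1/2},\qquad\|\Psi_2(0)\|\le K^C\delta^{3/4},\qquad\|\Psi_3(0)\|\le K^C\delta,$$
and $\|\Psi_4(s)\|\le K^C\delta/(1+s)$ for $0\le s\le1/g$.

*Proof.* Let $0\le s\le1/g$. Since $\tilde\varepsilon\ge\min(\varepsilon,1)$, the measure bound in §2.1 gives $\|c_i(s)\|^2\le K^C/(1+s)$. By (2.5),
$$\|c_i'(s)\Psi\|^2\le D\sup\big(\tilde\varepsilon e^{-2s\tilde\varepsilon}\big)\le\frac{K^C\delta^2}{1+s}.$$
Annihilators anticommute, so a differentiated factor can be moved next to $\Psi$. Hence
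$$\|\Psi_j(s)\|\le K^C(1+s)^{-j/2},\qquad\|\Psi_j'(s)\|\le K^C\delta(1+s)^{-j/2}.$$
For $j\le3$, integrate the derivative from $0$ to $1/\delta$, and use the first bound at the endpoint. For $j=2$ use also $\delta\ln(1+1/\delta)\le C\delta^{3/4}$. For $j=4$, integrate from $s$ to $1/g$. ∎

### 4.3 The Hamiltonian at low momenta

We Wick order $A^*W+W^*A-A^*A$ and take expectations. Recall that $w=1$ when $|k|,|k'|\le2$.

- The constant is $\rho_\sigma\rho_\tau$.
- By conservation of momentum and particle number, the quadratic terms give $-\rho_\tau\int_{|k|>2}n_{k\sigma}-\rho_\sigma\int_{|k|>2}n_{k\tau}=O(D)$.
- Quartic terms containing both a $c$ and a $c^*$ give $O(K^C\delta^{3/2})$, by Lemma 9.
- The term of $A^*W$ with four factors $c^*$ equals the corresponding term of $A^*A$. These cancel, and so do their adjoints.
- The term of $A^*W$ with four factors $c$, summed over $\sigma<\tau$, has expectation $L^{-d}\langle\mathcal M[w]\rangle$. Its adjoint comes from $W^*A$.

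The constraint $k+k'=r+r'$ in $\mathcal M$ may be dropped inside an expectation. So Lemma 9 gives
$$L^{-d}\big|\langle\mathcal M[we^{-s\tilde\omega}]\rangle\big|\le\frac{K^C\delta}{1+s}\qquad(0\le s\le1/g).\tag{4.7}$$
The same Wick ordering shows that $\langle A^*A\rangle=\rho_\sigma\rho_\tau+O(K^C\delta)$. Lemma 8 now becomes
$$\mathcal E(\Psi)\ge(g+g^2\Gamma)\Pi+D+2gL^{-d}\operatorname{Re}\langle\mathcal M[w]\rangle-Cg^2/K-K^Cg\delta^{3/2}.\tag{4.8}$$

Combining (4.1), (4.8) and the case $s=0$ of (4.7), we get $\delta^2\le K^Cg\delta$. Therefore
$$\delta\le K^Cg.\tag{4.9}$$

We have $w=\tilde\omega\tilde t+we^{-s_0\tilde\omega}$. Choose the power $s_0=K^C\ge K$ so that the right side of (4.7) is at most $g/K$ at $s=s_0$. For small $\alpha$ we have $s_0\le1/g$, as required.

Next,
$$\sum_{k,\sigma}\tilde\varepsilon_{k\sigma}\Theta_{k\sigma}c_{k\sigma}=\Big[\mathcal M[\tilde t],\sum_{k,\sigma}\tilde\varepsilon_{k\sigma}c^*_{k\sigma}c_{k\sigma}\Big]=\mathcal M[\tilde\omega\tilde t].$$
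Completing the square in (4.8) thus gives
$$\mathcal E(\Psi)\ge(g+g^2\Gamma)\Pi+\mathcal S-g^2\sum_\sigma\int_k\tilde\varepsilon_{k\sigma}\|\Theta^*_{k\sigma}\Psi\|^2-Cg^2/K-K^Cg^{5/2}.\tag{4.10}$$

**Lemma 10.** For real weights with $|\psi_\sigma(k)|\le4K^2$,
$$\sum_\sigma\int_k\psi_\sigma(k)\|\Theta_{k\sigma}^*\Psi\|^2=\int_{\rm ex}\psi^{(4)}\tilde t^{\,2}+O(K^Cg).$$

*Proof.* The kernel $w$ is regular, and $e^{-s\tilde\omega}$ is a product of four functions of one momentum each. So $\mathcal M[\tilde t]=\int M(x)\,dx$, where $M$ is a tame superposition of products of four annihilators.

It follows that $\sum_{k,\sigma}\psi_\sigma(k)\Theta_{k\sigma}\Theta^*_{k\sigma}$ is a superposition, with total weight at most $K^C$, of operators
$$\iint\phi_0(x-y)\,M_3(x)M_3'(y)^*\,dx\,dy.$$
Here $M_3$ and $M_3'$ are products of three annihilators. The Fourier transform of $\phi_0$ is bounded by $4K^2$ and supported in $|k|\le4K$. We Wick order this expression and use Lemma 9 and (4.9).

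- The uncontracted term has expectation $-\iint\phi_0(x-y)\langle M_3'(y)\Psi,M_3(x)\Psi\rangle$. Convolution with $\phi_0$ has norm at most $4K^2$ on $L^2$, so this is $O(L^dK^C\delta^2)$.
- A term with one or two contractions has a further kernel $\phi_1(x-y)$ with $\|\phi_1\|_2\le K^C$, so that $\|\phi_0\phi_1\|_1\le K^C$. It still contains both a $c$ and a $c^*$, so its expectation is $O(L^dK^C\delta)$.
- The fully contracted terms add up to the expectation in $\Omega$. Since $\Theta^*_{k\sigma}\Omega=c_{k\sigma}\mathcal M[\tilde t]^*\Omega$, this equals $L^d\int_{\rm ex}\psi^{(4)}\tilde t^{\,2}$. ∎

*Proof of Proposition 7.* Apply Lemma 10 to (4.10), with $\psi=\tilde\varepsilon$ and hence $\psi^{(4)}=\tilde\omega$. The function $\tilde\omega\tilde t^{\,2}$ is bounded, compactly supported and piecewise continuous, so its Riemann sums converge. By (4.2) and (4.3),
$$\Gamma\Pi-\int_{\rm ex}\tilde\omega\tilde t^{\,2}\ge\Gamma\Pi-\int_{\rm ex}\frac{1-\chi(p)}\omega-\frac CK=I+O(1/K).$$
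In the last step we used that $Q=1$ and $1/\omega-1/(2p^2)=O(|p|^{-4})$ on the support of $\chi$. ∎

## 5. Proofs of the theorems

Choose $\alpha$ so small that all the smallness conditions above hold and the errors $K^Cg^{1/2}$ are at most $1/K$.

*Proof of Theorem 1.* Since $H$ commutes with translations, it has an admissible ground state $\Psi$. Proposition 3 gives
$$\mathcal E(\Psi)\le g\Pi+g^2I+Cg^2K^{-1/6}.$$
By (2.2), this implies (4.1).

Replace $v$ by $\min(v,n)$, which can only lower $\mathcal E(\Psi)$. By monotone convergence of the quadratic forms in the variational principle of §2.2, the scattering length of $\min(v,n)$ tends to $\mathfrak a$. Fix $n$, independently of $L$, so that $g$ changes by at most $g^3$. Proposition 7 then applies, and gives
$$\mathcal E(\Psi)\ge g\Pi+g^2I+\mathcal S-Cg^2/K.$$
Since $\mathcal S\ge0$ and $L^{-d}E_0\to e_0$, Theorem 1 follows for any $\theta\le\alpha/6$. ∎

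*Proof of Theorem 2.* Every ground state is an orthogonal sum of ground states of definite momentum, and $n_{k\sigma}$ is the corresponding convex combination. Our estimates are uniform over admissible ground states, so it suffices to treat those. For them, the two bounds above give $\mathcal S\le Cg^2K^{-1/6}$.

We have $|\psi|\le\min(1,\tilde\varepsilon)$. Lemma 10, (4.3) and (2.2) give $\sum_\sigma\int_k\|\Theta^*_{k\sigma}\Psi\|^2\le C$. By Cauchy–Schwarz,
$$\Big|\sum_\sigma\int_k\psi_\sigma(k)\big(n_{k\sigma}-g^2\|\Theta^*_{k\sigma}\Psi\|^2\big)\Big|\le\mathcal S+Cg\,\mathcal S^{1/2}\le Cg^2K^{-1/12}.$$

By Lemma 10, it remains to replace $\tilde t^{\,2}$ by $\omega^{-2}$ after letting $L\to\infty$. We have $0\le\tilde t\le1/\omega$ everywhere, and $\tilde t=(1-e^{-s_0\omega})/\omega$ when $|k|,|k'|\le K$. Thus (2.2) gives
$$0\le\int_{\rm ex}(\omega^{-2}-\tilde t^{\,2})\le\frac CK+2\int_{\rm ex}\frac{e^{-s_0\omega}}{\omega^2}\le\frac CK.$$
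Both theorems therefore hold with $\theta=\alpha/12$. ∎

## References

[BBCOS] G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, *The Lee–Huang–Yang energy for a dilute gas of hard spheres: an upper bound*, arXiv:2603.13084.

[Be] V. A. Belyakov, Sov. Phys. JETP **13** (1961), 850–851.

[BGLL] N. Benedikter, E. L. Giacomelli, A. B. Lauritsen, S. Lill, *Mesoscopic observables of the dilute Fermi gas at low energy*, arXiv:2602.12067.

[CK] F. Coester, H. Kümmel, *Short-range correlations in nuclear wave functions*, Nucl. Phys. **17** (1960), 477–485.

[CWZ] X. Chen, J. Wu, Z. Zhang, *The second order Huang–Yang approximation to the Fermi thermodynamic pressure*, arXiv:2505.23136.

[FS] S. Fournais, J. P. Solovej, *The energy of dilute Bose gases*, Ann. of Math. **192** (2020), 893–976.

[GGR] M. Gaudin, J. Gillespie, G. Ripka, *Jastrow correlations*, Nucl. Phys. A **176** (1971), 237–260.

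[GHNS1] E. L. Giacomelli, C. Hainzl, P. T. Nam, R. Seiringer, *The Huang–Yang formula for the low-density Fermi gas: upper bound*, Comm. Pure Appl. Math. **79** (2026); arXiv:2409.17914.

[GHNS2] E. L. Giacomelli, C. Hainzl, P. T. Nam, R. Seiringer, *The Huang–Yang conjecture for the low-density Fermi gas*, arXiv:2505.22340.

[HSS] C. Hainzl, F. Saxler, R. Seiringer, *The Huang–Yang formula for a two-dimensional Fermi gas: upper bound*, arXiv:2606.03356.

[HY] K. Huang, C. N. Yang, *Quantum-mechanical many-body problem with hard-sphere interaction*, Phys. Rev. **105** (1957), 767–775.

[La] A. B. Lauritsen, *Almost optimal upper bound for the ground state energy of a dilute Fermi gas via cluster expansion*, Ann. Henri Poincaré **26** (2025), 203–243.

[LS] A. B. Lauritsen, R. Seiringer, *Ground state energy of the dilute spin-polarized Fermi gas: upper bound via cluster expansion*, J. Funct. Anal. **286** (2024), no. 7.

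[LSS] E. H. Lieb, R. Seiringer, J. P. Solovej, *Ground-state energy of the low-density Fermi gas*, Phys. Rev. A **71** (2005), 053605.

[LSSY] E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason, *The Mathematics of the Bose Gas and its Condensation*, Birkhäuser, 2005.

[Ro] D. W. Robinson, *The Thermodynamic Pressure in Quantum Statistical Mechanics*, Lecture Notes in Physics 9, Springer, 1971.
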